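\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathtools,esint}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\renewcommand{\d}{\mathop{}\mathopen{}\mathrm{d}}
\newcommand{\ve}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\step}[1]{\medskip\noindent\textsc{$\bullet$ #1}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[Two-dimensional symmetry for Allen--Cahn systems]{Two-dimensional symmetry of minimizers\\ for Allen--Cahn systems\\ with two heteroclinic connections}
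\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study bounded entire minimizers $u:\R^d\to\R^n$ of $\int\frac12|\nabla u|^2+W(u)$ when the two wells of $W$ are joined by exactly two minimizing heteroclinic connections, both nondegenerate. One-dimensional symmetry fails for these potentials, because of the planar double layers of Alama--Bronsard--Gui and Schatzman. We prove that if the double layer is unique and nondegenerate, then for $d\le7$ every minimizer is, up to a rigid motion, a well, a connection or the double layer. This is a codimension-two counterpart of Savin's theorem. It requires no symmetry of $W$ and no condition on $u$ at infinity, and its hypotheses are verified for an explicit quartic potential. The proof shows that the two connections are separated, inside the interface, by a wall whose blow-downs minimize area. We also show that uniqueness cannot be dropped: if the set of double layers is disconnected, there is a minimizer on $\R^3$ which is invariant in no direction.
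\end{abstract}

\maketitle

\section{Introduction}

Given a potential $W:\R^n\to\R^+$ with two zeros $a^\pm$, the transition between these two phases is described by the energy
\begin{equation}\label{energy}
\big(u:\R^d\to\R^n\big)\mapsto\int\Big(\frac12|\nabla u|^2+W(u)\Big)\d x
\end{equation}
and by its Euler--Lagrange system $\Delta u=\nabla W(u)$. Bounded entire minimizers of \eqref{energy} are the profiles that can be seen when a minimizing diffuse interface is magnified at the scale of its thickness. The simplest non-constant ones depend on one variable, and are the minimizing heteroclinic connections from $a^-$ to $a^+$. For the scalar equation there are no others when $d\le7$. This is Savin's theorem \cite{Savin}, the variational form of the De Giorgi conjecture; see \cite{Wang} for a second proof and \cite{LWW} for counterexamples when $d\ge8$.

For systems the statement is false already in the plane. There may be two minimizing connections $z^-,z^+$ which are not translates of each other, and then there is a minimizer $U(s,t)$ with
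\begin{equation}\label{double}
U(s,t)\to a^\pm\ \text{ as }s\to\pm\infty,\qquad U(s,t)\to z^\pm(s-c^\pm)\ \text{ as }t\to\pm\infty.
\end{equation}
These \emph{double layers} were discovered by Alama, Bronsard and Gui \cite{ABG} for symmetric potentials, and constructed without symmetry by Schatzman \cite{Sch}. Monteil and Santambrogio \cite{MS} obtained them as weighted geodesics in a space of profiles; see also \cite{Fusco,Smy20}. As is stressed in \cite{MS}, their existence means that the picture near a vectorial interface is richer than the De Giorgi conjecture predicts. One would like to know how much richer. Are the double layers the only new minimizers, or do further ones appear as $d$ increases?

The classification results that we know of are either planar or restricted to symmetric maps. Fusco \cite{Fusco} proved that a planar minimizer which stays away from one well in a half-plane, and from the other well in an opposite half-plane, is a connection or satisfies \eqref{double}. Sandier and Sternberg \cite{SS} proved that planar two-phase minimizers are one-dimensional when the connection is unique, and Geng \cite{Geng} classified the planar minimizers for a particular triple-well potential. In higher dimension, Alikakos and Fusco \cite{AF16} obtained rigidity results for symmetric minimizers, and Alessio and Montecchiari \cite{AM} built three-dimensional solutions under symmetry constraints. The scalar methods do not carry over. The proof in \cite{Savin} rests on the comparison principle, and that in \cite{Wang} on Modica's inequality, which fails for systems \cite{Smy15} (see also \cite{Bethuel}).

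This paper answers the question for $d\le7$, in Schatzman's setting and without symmetry. \emph{If the double layer $U$ is unique up to translations and nondegenerate, then up to rigid motions there are exactly five minimizers:}
\[
a^-,\qquad a^+,\qquad z^-(x_1),\qquad z^+(x_1),\qquad U(x_1,x_2).
\]
\emph{If instead there are finitely many double layers, and at least two, then there is a minimizer on $\R^3$ which depends on all three variables.} The double layer is concentrated around a set of codimension two. Rigidity in codimension two was proved for the self-dual abelian Higgs model in \cite{DHP}, where a Modica-type inequality is available.

We start from the viewpoint of \cite{ABG,Sch,Fusco,MS}: a map $u(s,x')$ is seen as a function of $x'$ with values in a space of profiles $s\mapsto v(s)$, on which the one-dimensional energy acts as a new potential $\W$. For $d\ge3$ this is a second phase transition problem, set on the interface itself, whose phases are $z^-$ and $z^+$. We call \emph{wall} the set that separates them. Two difficulties arise. It is not known in advance that $u$ can be read in this way, with an energy of the size of a wall. Moreover, the wells of $\W$ are lines of translates. The height of the interface is therefore an additional unknown, which is not controlled by the potential and which interacts with the wall at long range.

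Section \ref{sectionPrelim} contains the assumptions and some elementary tools. In Section \ref{sectionFlat} we prove an abstract flatness theorem for diffuse perimeters. Its proof compares the phase function with a set that minimizes a weighted and penalized perimeter. The penalization is in the spirit of the selection principle of \cite{CL}, and the competitor is estimated by the tube argument of \cite{HK}. In Section \ref{sectionWall} this theorem is applied twice, to the interface and then to the wall. The height is controlled through a conservation law, the higher-dimensional form of the Hamiltonian identities of \cite{Gui,Fusco}. In Section \ref{sectionUnique} we prove a stability inequality for the double layer and deduce the classification. In Section \ref{sectionThree} the three-dimensional minimizers are obtained by penalization and a degree argument. Appendix \ref{AppA} gives an explicit potential for each of the two situations.

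Some comments on the hypotheses are in order. Apart from smoothness and the behaviour of $W$ at infinity, Sections \ref{sectionPrelim}--\ref{sectionWall} use only the assumptions under which Schatzman constructs one double layer. Minimality cannot be replaced by criticality, in view of the periodic solutions of \cite{BLO}. The restriction on $d$ enters only through Simons' theorem \cite{Simons}. We do not prove that it is optimal for our potentials, nor that uniqueness and nondegeneracy of the double layer are generic.

To sum up, the results of the paper are:
\begin{itemize}
\item the classification of all minimizers for $d\le7$, and of the asymptotically flat ones for $d=8$, when the double layer is unique and nondegenerate (Theorem \ref{mainthm});
\item with no assumption on double layers, the area-minimality of the blow-downs of the wall in every dimension, and its quantitative flatness for $d\le8$, for asymptotically flat minimizers (Theorem \ref{wallthm});
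\item the existence of genuinely three-dimensional minimizers when the set of double layers is disconnected (Theorem \ref{threethm});
\item the uniqueness and nondegeneracy of the double layer for a family of quartic potentials (Theorem \ref{examplethm}).
\end{itemize}

\section{Heteroclinic connections and double layers}\label{sectionPrelim}

\subsection{Assumptions}
Let $\mathfrak E_W(v)=\int_\R\frac12|\dot v|^2+W(v)$, and let $T_cv=v(\cdot-c)$ and $\cC(v)=\{T_cv:c\in\R\}$. The following conditions are in force throughout.
\begin{description}
\item[(A1)] $W\in C^\infty(\R^n,\R^+)$ vanishes exactly at two points $a^\pm$, and $\nabla^2W(a^\pm)$ are positive definite;
\item[(A2)] $\nabla^2W$ is bounded from below, and $\nabla W(p)\cdot p\ge0$ for $|p|\ge M_0$, where $M_0>|a^\pm|$;
\item[(A3)] the minimizers of $\mathfrak E_W$ with $v(\pm\infty)=a^\pm$ form exactly two classes, $\cZ=\cC(z^-)\cup\cC(z^+)$, and the kernel of $-\partial_s^2+\nabla^2W(z^\pm)$ in $L^2$ is spanned by $\dot z^\pm$.
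\end{description}
A \emph{minimizer} is a map $u\in H^1_{loc}\cap L^\infty(\R^d,\R^n)$ whose energy on a ball cannot be lowered by a bounded perturbation supported in that ball. It is smooth, with bounded derivatives. It remains a minimizer when a dummy variable is added, so we may always suppose $d\ge3$.

Each $z^\pm$ is injective and avoids the wells. Their images are disjoint: otherwise, switching from one to the other would give a minimizer of $\mathfrak E_W$ contradicting uniqueness for the Cauchy problem. Hence
\[
\Gamma:=z^-(\R)\cup z^+(\R)\cup\{a^-,a^+\}
\]
is a Jordan curve.

\subsection{The space of profiles}
We write $\la\cdot,\cdot\ra$ and $\|\cdot\|$ for the scalar product and norm of $L^2(\R,\R^n)$, and $\|\cdot\|_1$ for the norm of $H^1(\R,\R^n)$. These always refer to the variable $s$. Set
\[
\sigma=\mathfrak E_W(z^\pm)=\|\dot z^\pm\|^2,\qquad X=z^++L^2(\R,\R^n),\qquad\W=\mathfrak E_W-\sigma:X\to[0,+\infty].
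\]
For $A\ge1$, let $\cP_A$ be the set of $v\in W^{2,\infty}(\R,\R^n)$ such that, for some $s_0$,
\[
|v(s)-a^\pm|+|\dot v(s)|+|\ddot v(s)|\le Ae^{-|s-s_0|/A}\qquad\text{for }\pm(s-s_0)\ge0.
\]
Modulo translations, $\cP_A$ is compact in $z^++H^1$. We have
\begin{equation}\label{coerc}
C^{-1}\dist_{H^1}(v,\cZ)^2\le\W(v)\le C\dist_{H^1}(v,\cZ)^2\qquad\text{for }v\in\cP_A.
\end{equation}
The upper bound is Taylor's formula, and holds whenever $\dist_{H^1}(v,\cZ)$ is bounded. The lower bound is proved in \cite[Section 7]{MS} when $\W(v)$ is small, and is trivial otherwise.

A curve $V\in H^1_{loc}(\R,X)$, also written $V(s,t)$, is \emph{admissible} if $\dist_{L^2}(V(t),\cC(z^\pm))\to0$ as $t\to\pm\infty$. We set
\[
\E(V)=\int_\R\Big(\frac12\|V_t\|^2+\W(V)\Big)\d t,\qquad\tau=\inf\{\E(V):V\text{ admissible}\}.
\]
A \emph{double layer} is an admissible curve with $\E(V)=\tau$ and with values in some $\cP_A$. By \cite{Sch} and \cite[Section 7]{MS}, the infimum $\tau>0$ is attained by a bounded solution satisfying \eqref{double} uniformly. By \textbf{(A1)} its convergence as $s\to\pm\infty$ is exponential, so double layers exist. By Fubini's theorem, connections and double layers are minimizers in every dimension.

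\begin{lemma}\label{layer}
Every double layer $U$ satisfies
\begin{equation}\label{hamilton}
\la U_s,U_t\ra=0,\qquad\|U_t\|^2=2\W(U),\qquad\|U_t\|_1+\|U_{tt}\|_1\le Ce^{-|t|/C}.
\end{equation}
In particular $\int\|U_t\|^2\d t=\tau$, and $U(t)$ converges exponentially in $H^1$ to an element of $\cC(z^\pm)$ as $t\to\pm\infty$.
\end{lemma}
\begin{proof}
The identities come from the variations $T_{\ve\lambda(t)}U(t)$ and $U(t+\ve\lambda(t))$ with $\lambda'\in C_c^\infty(\R)$. Let $a(t)$ be the smaller of the integrals of $\|U_t\|^2$ over $(-\infty,t)$ and $(t,+\infty)$. We claim that
\begin{equation}\label{tail}
a(t)\le C\,\W(U(t)).
\end{equation}
This is clear unless $\W(U(t))$ is small. In that case, join $U(t)$ to a nearest point $z\in\cZ$ by a segment run in unit time. Use this segment, followed by the constant $z$, in place of the future of $U$ if $z\in\cC(z^+)$, and in place of its past otherwise. Minimality and \eqref{coerc} give \eqref{tail}. Thus $a\le C|a'|$, and $a(t)\le\tau e^{-|t-t_0|/C}$, where $a(t_0)=\tau/2$. Interior estimates for $\Delta U_t=\nabla^2W(U)U_t$ conclude the proof.
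\end{proof}

From now on a double layer $U$ is fixed, and the representatives $z^\pm$ are chosen so that $U(\pm\infty)=z^\pm$. The next lemma assigns a position and a type to each profile.

\begin{lemma}\label{center}
There are $C^1$ functions $m,\kappa:X\to\R$, whose $L^2$-gradients are Lipschitz on bounded sets, such that
\[
m(T_cv)=m(v)+c,\qquad\kappa(T_cv)=\kappa(v),\qquad m(z^\pm)=0,\qquad\nabla m(z^\pm)=-\dot z^\pm/\sigma,
\]
$\kappa=0$ near $\cC(z^-)$ and $\kappa=1$ near $\cC(z^+)$. If $\omega(v):=\dot v+\sigma\nabla m(v)$, then for $v,\tilde v\in\cP_A$
\begin{equation}\label{omega}
\min_\pm\|v-T_{m(v)}z^\pm\|_1^2+\|\omega(v)\|^2\le C\W(v),\qquad\|\omega(v)-\omega(\tilde v)\|\le C\|v-\tilde v\|_1.
\end{equation}
\end{lemma}
\begin{proof}
Take $\chi\in C_c^\infty(\R^n)$ equal to $0$ near $a^-$ and to $1$ near $a^+$, and let $m_0(v)=\int(\one_{s>0}-\chi(v))\d s$. Then $m_0(T_cv)=m_0(v)+c$, and $\nabla m_0(v)=-\nabla\chi(v)$ is Lipschitz on $X$. Modifying $\chi$ near one point of each arc of $\Gamma$, we get $m_0(z^\pm)=0$. Let $r^\pm(v)=v-T_{m_0(v)}z^\pm$, and let $\vartheta$ be a cut-off function equal to $1$ near $0$, with small support. We put
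\[
\kappa=\vartheta(\|r^+\|^2),\qquad m=m_0-\frac1\sigma\sum_\pm\vartheta(\|r^\pm\|^2)\,\la r^\pm,T_{m_0}\dot z^\pm\ra .
\]
The differential of $r^\pm$ at $z^\pm$ is $\xi\mapsto\xi+\la\nabla m_0,\xi\ra\dot z^\pm$, which gives the value of $\nabla m(z^\pm)$. By equivariance, $\nabla m$ is bounded and Lipschitz on $\cP_A$. Since $\omega$ vanishes on $\cZ$, \eqref{omega} follows from \eqref{coerc}.
\end{proof}

\subsection{Three energy densities}
We write $x=(s,x')=(s,t,y)$ with $y\in\R^{d-2}$, and $\nabla'$ for the gradient in $x'$. Define, on $\R^d$, $\R^{d-1}$ and $\R^{d-2}$ respectively,
\begin{align*}
e_0(u)&=\tfrac12|\nabla u|^2+W(u),\\
e_1(u)&=\textstyle\int e_0(u)\d s-\sigma=\frac12\|\nabla'u\|^2+\W(u(\cdot,x')),\\
e_2(u)&=\textstyle\int e_1(u)\d t-\tau=\frac12\int\|\nabla_yu\|^2\d t+\E(u(\cdot,\cdot,y))-\tau.
\end{align*}
We use $e_1$ only for maps whose slices $u(\cdot,x')$ lie in $X$, and $e_2$ only for maps whose slices $u(\cdot,\cdot,y)$ are admissible. Each $e_j$ is then the sum of a Dirichlet term and of a nonnegative potential term.

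Fix a smooth, positive, nonincreasing function $\bar\zeta$ on $\R^+$, equal to $1$ on $[0,1]$ and to $e^{-r}$ for $r\ge2$. The \emph{weight} of a ball $B_R=B_R(x_0)$ is $\zeta=\bar\zeta(|\cdot-x_0|/R)$. It satisfies $|\nabla\zeta|\le C\zeta/R$.

\begin{lemma}\label{comparison}
Let $j\in\{0,1,2\}$, let $u$ be a minimizer and $v$ a bounded Lipschitz map. Suppose that $e_j(u)$, $e_j(v)$ and $\delta_j:=\int_{\R^j}|u-v|^2$ are locally integrable on $\R^{d-j}$. Then, for every ball $B_R\subset\R^{d-j}$ with $R\ge2$,
\begin{align}
\fint_{B_R}e_j(u)&\le C\fint_{B_{2R}}e_j(v)+\frac CR\fint_{B_{2R}}\big(e_j(u)+\delta_j\big),\label{rough}\\
\int\zeta e_j(u)&\le\int\zeta e_j(v)+\frac CR\int_{\R^{d-j}\setminus B_R}\zeta\big(e_j(u)+e_j(v)+\delta_j\big).\label{sharp}
\end{align}
\end{lemma}
\begin{proof}
Let $\theta:\R^{d-j}\to[0,1]$ be $1$-Lipschitz. The potential term of $e_j$ is semi-convex for the $L^2(\R^j)$ norm by \textbf{(A2)}, so
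\begin{equation}\label{semiconvex}
e_j\big((1-\theta)u+\theta v\big)\le C\big(e_j(u)+e_j(v)+\delta_j\big).
\end{equation}
Take $\theta=1$ on $B_r$ and $\theta=0$ outside $B_{r+1}$. The perturbation $\theta(v-u)$ is not compactly supported if $j\ge1$. However, it can be cut off at large $|t|$ (if $j=2$) and then at large $|s|$, at an arbitrarily small cost, by \eqref{semiconvex} for the lower indices. Minimality therefore gives
\[
\int_{B_r}e_j(u)\le\int_{B_r}e_j(v)+C\int_{B_{r+1}\setminus B_r}\big(e_j(u)+e_j(v)+\delta_j\big).
\]
Averaging over $r\in(R,2R-1)$ gives \eqref{rough}. Integrating against $-\frac{\d}{\d r}\bar\zeta(r/R)$ gives \eqref{sharp}.
\end{proof}

We denote by $f_L$ the convolution of $f$ with a standard mollifier supported in $B_L$, and recall that $\int_{B_R}|f-f_L|^2\le L^2\int_{B_{R+L}}|\nabla f|^2$. We also need two classical estimates.

\begin{lemma}\label{poisson}
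Let $f,Q$ be smooth on $\R^N$, with $\Delta f=\dv Q$. For concentric balls with $r\le R$,
\begin{equation}\label{poisson1}
\fint_{B_r}|\nabla f|^2\le C\fint_{B_R}|\nabla f|^2+C\Big(\frac Rr\Big)^N\fint_{B_R}|Q|^2.
\end{equation}
If moreover $\fint_{B_R}|\nabla f|^2\to0$ as $R\to\infty$, then
\begin{equation}\label{poisson2}
\Big(\fint_{B_r}|\nabla f|^2\Big)^{1/2}\le C\sum_{i\ge0}\Big(\fint_{B_{2^ir}}|Q|^2\Big)^{1/2}.
\end{equation}
\end{lemma}
\begin{proof}
The harmonic replacement $f^R$ of $f$ in $B_R$ satisfies $\int_{B_R}|\nabla(f-f^R)|^2\le\int_{B_R}|Q|^2$. For a harmonic function, the mean of the squared gradient over $B_r$ increases with $r$. Apply this to $f^R$ to get \eqref{poisson1}, and to the differences $f^{2^{i+1}r}-f^{2^ir}$ to get \eqref{poisson2}.
\end{proof}

\section{Flatness of diffuse perimeters at large scales}\label{sectionFlat}

Let $N\ge2$ and $C_0\ge2$. We consider a Lipschitz function $\varphi:\R^N\to[0,1]$, a function $e:\R^N\to\R^+$, a non-empty set $S\supset\{\varphi=\frac12\}$, and a probability density $q$ on $\R$ with $q(t)\le C_0e^{-|t|/C_0}$. We assume that, for every ball $B_R=B_R(x_0)$ with $R\ge C_0$ and its weight $\zeta$:
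\begin{description}
\item[(H1)] $|\nabla\varphi|\le e$, $\ \varphi(1-\varphi)\le C_0e$, and $\int_{B_R}e\le C_0R^{N-1}$;
\item[(H2)] for every $1$-Lipschitz function $\rho:\R^N\to\R$,
\[
\int\zeta e\le\int\zeta q(\rho)+\frac{C_0}R\int_{\R^N\setminus B_R}\zeta|\varphi-\one_{\rho>0}|+\frac{C_0}{R^{1/3}}\Big(R^{N-1}+\int\zeta e^{-|\rho|/C_0}\Big);
\]
\item[(H3)] if $x_0\in S$, then $\int_{B_R}\varphi$ and $\int_{B_R}(1-\varphi)$ are both at least $R^N/C_0$.
\end{description}
A set $E$ is a \emph{blow-down} of $\varphi$ if $\varphi(R_i\,\cdot)\to\one_E$ in $L^1_{loc}$ for some sequence $R_i\to\infty$. We write $x=(x_1,\bar x)$.

\begin{theorem}\label{flatthm}
Every sequence $R_i\to\infty$ has a subsequence producing a blow-down. Every blow-down is a perimeter minimizer different from $\emptyset$ and $\R^N$, and hence a half-space if $N\le7$.

Suppose that some blow-down is a half-space, with inner normal $\nu=(1,0,\dots,0)$, and let $0<\beta\le\frac1{6N}$. Then $S$ contains a graph $\{x_1=f(\bar x)\}$ over $\R^{N-1}$ such that
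\begin{equation}\label{graph}
|f(\bar x)-f(\bar x')|\le C(1+|\bar x-\bar x'|)^{1-\beta},\qquad|x_1-f(\bar x)|\le C(1+\dist(x,S)),
\end{equation}
and $\varphi-\frac12$ has the sign of $x_1-f(\bar x)$ where $|x_1-f(\bar x)|\ge C$. Moreover,
\begin{equation}\label{L1flat}
\fint_{B_R(x_0)}|\varphi-\one_{(x-x_0)\cdot\nu>0}|\le CR^{-\beta}\qquad\text{for }x_0\in S,\ R\ge1.
\end{equation}
The constant $C$ depends only on $N$ and $C_0$.
\end{theorem}

We use the regularity theory of almost minimizers of the perimeter, for which we refer to \cite{Tam} and \cite[Part III]{Maggi}.

\begin{proof}
We may take $\beta=\frac1{6N}$.

\step{Step 1: selection of a set.} Fix a ball $B_R$ with $R$ large. Let $\xi$ be smooth, with $0\le\xi\le1$, $\xi=0$ on $B_{R/2}$ and $\xi=1$ outside $B_R$. Put $\Lambda=R^{-7/6}+C_0\xi/R$, and let $F\subset\R^N$ minimize
\[
J(F)=P_\zeta(F)+\int\zeta\Lambda|\varphi-\one_F|,\qquad\text{where }P_\zeta(F)=\int\zeta\d|D\one_F|.
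\]
Such a set exists by the direct method. By the coarea formula and \textbf{(H1)},
\begin{equation}\label{Jupper}
J(F)\le\int_0^1J(\{\varphi>\lambda\})\d\lambda=\int\zeta|\nabla\varphi|+2\int\zeta\Lambda\varphi(1-\varphi)\le\int\zeta e+CR^{N-2}.
\end{equation}
In particular $P_\zeta(F)\le CR^{N-1}$. Also, whenever $F\triangle F'\Subset B_{R/2}$,
\begin{equation}\label{almostmin}
P(F;B_{R/2})\le P(F';B_{R/2})+R^{-7/6}|F\triangle F'|.
\end{equation}

\step{Step 2: the set is close to $\varphi$.} The set $F$ is locally an almost minimizer of the perimeter. We take its open representative, whose boundary is negligible. Since $|\varphi-\one_F|=\varphi+(1-2\varphi)\one_F$ and $\varphi$ is Lipschitz, the regular part of $\partial F$ is of class $C^2$. Its mean curvature is bounded by $|\nabla\log\zeta|+\Lambda\le C/R$.

Let $\rho$ be the signed distance to $\partial F$, positive in $F$. If $p\in\partial F$ is a nearest point to some $x\notin\partial F$, then the boundary of a tangent cone at $p$ lies in a half-space. It is thus a hyperplane, and $p$ is regular. So $x=p+t\nu_F(p)$, where $t=\rho(x)$ and $\nu_F$ is the inner normal. At such a pair, the Jacobian of $(p,t)\mapsto p+t\nu_F(p)$ is $\prod_i(1-tk_i)$, where the $k_i$ are the principal curvatures. All the factors are nonnegative, so the product is at most $e^{-t\sum k_i}\le e^{C|t|/R}$. As $\zeta(x)\le\zeta(p)e^{C|t|/R}$, the area formula gives
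\[
\int\zeta\,\psi(\rho)\le P_\zeta(F)\int_\R\psi(t)e^{C|t|/R}\d t\qquad\text{for every }\psi\ge0.
\]
We insert this in \textbf{(H2)}, with $\psi=q$ and with $\psi=e^{-|t|/C_0}$. (If $\partial F=\emptyset$ we use constant functions $\rho\to\pm\infty$ instead.) The result is
\[
\int\zeta e\le J(F)-R^{-7/6}\int\zeta|\varphi-\one_F|+CR^{N-4/3}.
\]
Together with \eqref{Jupper}, this yields
\begin{equation}\label{close}
\fint_{B_R}|\varphi-\one_F|\le CR^{-1/6}.
\end{equation}
After rescaling $B_R$ to $B_1$, the coefficient in \eqref{almostmin} becomes $R^{-1/6}$. The first part of the theorem now follows from the compactness of almost minimizers, \textbf{(H3)} and Simons' theorem.

\step{Step 3: improvement of flatness.} Fix a center $x_0$ and let $\delta(R)=\inf_H\fint_{B_R}|\varphi-\one_H|$, where $H$ ranges over all half-spaces. Put $\delta=\delta(R)+R^{-1/6}$. By \eqref{close}, the rescaled set $F$ is at $L^1(B_1)$-distance at most $C\delta$ from a half-space $H$. If $\delta$ is small, De Giorgi's theorem shows that either $\partial F$ misses $B_{1/16}$, or it is a graph over $\partial H$ in $B_{1/4}$, with small $C^{1,1/4}$ norm. The graph function has $L^1$ norm at most $C\delta$ and mean curvature at most $\delta$. By linear estimates, its interior $C^{1,1/4}$ norm is at most $C\delta$. In both cases, for $\theta\le\frac1{16}$,
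\[
\delta(\theta R)\le C\theta^{1/4}\delta+C\theta^{-N}R^{-1/6}.
\]
Fixing $\theta$ small, we get $\delta(\theta R)\le\frac12\delta(R)+CR^{-1/6}$ whenever $\delta(R)\le\ve_0$ and $R\ge R_0$. If a blow-down is a half-space, then $\delta(R_i)\to0$ for every $x_0$. Iterating downwards from $R_i$ and letting $i\to\infty$, we obtain $\delta(R)\le CR^{-1/6}$ for all $x_0$ and all $R\ge1$.

\step{Step 4: conclusion.} Let $x_0\in S$, and let $H_R$ be a half-space with $\fint_{B_R}|\varphi-\one_{H_R}|\le CR^{-1/6}$. If $x\in S\cap B_{R/2}$, $C_0\le r\le R/2$ and $B_r(x)$ misses $\partial H_R$, then \textbf{(H3)} gives $r^N\le CR^{N-1/6}$. Hence, for large $R$, the set $S\cap B_{R/2}$ lies within $CR^{1-\beta}$ of $\partial H_R$. We may therefore move $\partial H_R$ so that it passes through $x_0$, with a mean error $CR^{-\beta}$. The normals then satisfy $|\nu_R-\nu_{R'}|\le CR^{-\beta}$ for $R\le R'\le2R$, so that $|\nu_R-\nu|\le CR^{-\beta}$. This proves \eqref{L1flat}, and also
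\[
|(x-x_0)\cdot\nu|\le C(1+|\bar x-\bar x_0|)^{1-\beta}\qquad\text{for }x,x_0\in S.
\]
The two cones $\{\pm(x-x_0)\cdot\nu>C+|\bar x-\bar x_0|\}$ thus miss $S$. On each of them $\varphi-\frac12$ has a constant sign, which is $\pm$ by \eqref{L1flat}. So every line parallel to $\nu$ meets $S$. Choosing one point of $S$ on each line defines $f$, and the remaining assertions follow.
\end{proof}

\section{The interface and the wall}\label{sectionWall}

A minimizer $u$ is \emph{asymptotically flat} if $u(R_i\,\cdot)\to a^+\one_H+a^-\one_{\R^d\setminus H}$ in $L^1_{loc}$ for some half-space $H$ and some $R_i\to\infty$.

As in \cite{Baldo,MS}, we measure phases by weighted distances. Let $d_K$ be the geodesic distance on $\R^n$ with weight $\sqrt{2W}$, so that $d_K(a^-,a^+)=\sigma$. Let $d_{\mathcal K}$ be the infimum of $\int\sqrt{2\W(\gamma)}\,\|\dot\gamma\|$ over piecewise $C^1$ paths in $z^++H^1$. Running a path at speed $\sqrt{2\W}+\ve$ and letting $\ve\to0$ shows that $d_{\mathcal K}(\cC(z^-),\cC(z^+))\ge\tau$. We define
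\[
\varphi_0(x)=\min\Big\{1,\frac{d_K(a^-,u(x))}\sigma\Big\},\qquad\varphi_1(x')=\min\Big\{1,\frac{d_{\mathcal K}(\cC(z^-),u(\cdot,x'))}\tau\Big\},
\]
the second one as soon as the slices of $u$ lie in $z^++H^1$. The \emph{wall} of $u$ is the set $S_1=\{\varphi_1=\frac12\}\subset\R^{d-1}$. We write $e_j$ for $e_j(u)$, and fix $\beta=\frac1{6d}$. This section is devoted to the following structure theorem.

\begin{theorem}\label{wallthm}
Let $u$ be a non-constant minimizer on $\R^d$, $d\ge3$. If $d\le7$, then $u$ is asymptotically flat. In any dimension, if $u$ is asymptotically flat and the $s$-axis is directed by the inner normal of $H$, then:
\begin{enumerate}
\item all the slices $u(\cdot,x')$ lie in some $\cP_A$, and $\int_{B_R}e_1\le CR^{d-2}$ for every ball $B_R\subset\R^{d-1}$;
\item either $u=z(s)$ for some $z\in\cZ$, or $S_1\ne\emptyset$ and the blow-downs of $\varphi_1$ exist and are non-trivial perimeter minimizers in $\R^{d-1}$; they are half-spaces if $d\le8$;
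\item if a blow-down of $\varphi_1$ is a half-space and the $t$-axis is directed by its inner normal, then the slices $u(\cdot,\cdot,y)$ are admissible, and
\begin{equation}\label{walldecay}
e_1(t,y)\le C(1+|t-g_0(y)|)^{-5/4},\qquad\fint_{B_R}e_2\le CR^{-\beta}
\end{equation}
for every ball $B_R\subset\R^{d-2}$, where $g_0$ satisfies $|g_0(y)-g_0(y')|\le C(1+|y-y'|)^{1-\beta}$.
\end{enumerate}
The constants $A$ and $C$ depend on $u$ only through a bound on $\|u\|_{L^\infty}$.
\end{theorem}

\begin{proof}
\step{Step 1: the interface is a graph.} Let $S_0=\{x:\min_\pm|u(x)-a^\pm|\ge\delta\}$. We take $\delta$ so small that $S_0\supset\{\varphi_0=\frac12\}$ and $W$ is uniformly convex on the two disjoint balls $B_{2\delta}(a^\pm)$. On a ball which misses $S_0$ we have $\Delta|u-a|^2\ge c|u-a|^2$ for one of the wells $a$. Hence $u-a$ and its derivatives decay exponentially with the distance to $S_0$. In particular $S_0\ne\emptyset$.

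We check \textbf{(H1--3)} for $\varphi_0$, $e=e_0/\sigma$, $S_0$ and $q=|\dot z^+|^2/\sigma$. The pointwise bounds in \textbf{(H1)} follow from Young's inequality and \textbf{(A1)}, and the energy bound is \eqref{rough} with $v=a^-$. Next,
\begin{equation}\label{phase0}
|u-a^-|^2\le C(e_0+\varphi_0),\qquad|u-a^+|^2\le C(e_0+1-\varphi_0).
\end{equation}
The map $v=z^+(\rho)$ therefore satisfies $e_0(v)\le\sigma q(\rho)$ and $|u-v|^2\le C(e_0+|\varphi_0-\one_{\rho>0}|+e^{-|\rho|/C})$. So \eqref{sharp} gives \textbf{(H2)}.

For \textbf{(H3)} we use the density estimate of \cite{AF15}: if $a$ is a well, $0<\lambda<|a^+-a^-|$ and $|B_1(x)\cap\{|u-a|>\lambda\}|\ge\mu_0>0$, then $|B_R(x)\cap\{|u-a|>\lambda\}|\ge cR^d$ for $R\ge1$, with $c>0$ depending on $W,d,\lambda,\mu_0,\|u\|_{L^\infty}$. At a point of $S_0$ it applies to both wells with $\lambda=\delta/2$. With \eqref{phase0} and the energy bound, this gives \textbf{(H3)}.

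By Theorem \ref{flatthm}, $u$ is asymptotically flat if $d\le7$. In the asymptotically flat case we get a graph $\{s=f(x')\}$ satisfying \eqref{graph}. The exponential decay then shows that the slices lie in $\cP_A$, with $s_0=f(x')$. It also shows that $x'\mapsto u(\cdot,x')\in z^++H^1$ is smooth, with bounded derivatives. In particular $e_1\le C$.

\step{Step 2: an equation for the height.} From now on $N=d-1$. Let $h(x')=m(u(\cdot,x'))$, so that $|h-f|\le C$ and $|\nabla h|^2\le Ce_1$. The vector field $\Pi=\la u_s,\nabla'u\ra$ satisfies
\[
\dv\Pi=\la\partial_s\nabla'u,\nabla'u\ra+\la u_s,\nabla W(u)-u_{ss}\ra=0,
\]
because each integrand is a derivative in $s$. By Lemma \ref{center},
\begin{equation}\label{heighteq}
Q:=\sigma\nabla h+\Pi=\la\omega(u),\nabla'u\ra,\qquad\sigma\Delta h=\dv Q,\qquad|Q|\le Ce_1.
\end{equation}
The gain is that $Q$ is of the order of $e_1$, whereas $\nabla h$ is only of the order of $\sqrt{e_1}$.

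Young's inequality gives $|\nabla\varphi_1|\le e_1/\tau$. Using segments as paths, we find $\varphi_1\le C\|u-T_hz^-\|_1^2$ and $1-\varphi_1\le C\|u-T_hz^+\|_1^2$. With \eqref{omega}, it follows that $\varphi_1(1-\varphi_1)\le Ce_1$ and
\begin{equation}\label{phase1}
\|u-T_hz^-\|^2\le C(e_1+\varphi_1),\qquad\|u-T_hz^+\|^2\le C(e_1+1-\varphi_1).
\end{equation}
For balls with a given center, put
\[
\bar e(R)=\fint_{B_R}e_1,\qquad\mu(R)=\min\Big\{\fint_{B_R}\varphi_1,\fint_{B_R}(1-\varphi_1)\Big\}.
\]
We apply \eqref{rough} with $v=T_{h_L}z^\pm$, for which $e_1(v)=\frac\sigma2|\nabla h_L|^2$. For $R\ge2$ and $1\le L\le R$ this gives
\begin{equation}\label{master}
\bar e(R)\le C\fint_{B_{2R}}|\nabla h_L|^2+\frac{CL^2}R\,\bar e(3R)+\frac CR\,\mu(2R).
\end{equation}

\step{Step 3: proof of (1).} By \eqref{graph}, $|\nabla h_L|\le CL^{-\beta}$. So \eqref{master} with $L=R^{1/3}$ gives $\bar e(R)\le CR^{-2\beta/3}$.

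Suppose now that $\bar e(R)\le CR^{-\gamma}$ for all balls, with $0<\gamma\le1$. Then $|Q_L|\le CL^{-\gamma}$, and $\fint_{B_R}|Q_L|^2\le C(LR)^{-\gamma}$ for $R\ge L\ge1$. By \eqref{poisson2},
\begin{equation}\label{hL}
\fint_{B_R}|\nabla h_L|^2\le C(LR)^{-\gamma}\qquad\text{for }R\ge L\ge1.
\end{equation}
Taking again $L=R^{1/3}$ in \eqref{master}, we can replace $\gamma$ by $\min\{4\gamma/3,1\}$. After finitely many steps $\gamma=1$, which proves (1). One more application of \eqref{master} yields
\begin{equation}\label{nowall}
\bar e(R)\le CR^{-4/3}+CR^{-1}\mu(2R).
\end{equation}

\step{Step 4: decay away from the wall.} We claim that there are $\ve_0,R_0>0$ such that, for balls centered at $x'$,
\begin{equation}\label{clearing}
R\ge R_0\ \text{ and }\ R\,\bar e(R)\le\ve_0\quad\Longrightarrow\quad e_1(x')\le CR^{1/12}\,\bar e(R).
\end{equation}
One of the functions $(\varphi_1-\frac12)_\pm$ vanishes on half of $B_r$. The Sobolev--Poincar\'e inequality for this function, and $\varphi_1(1-\varphi_1)\le Ce_1$, give
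\[
\mu(r)\le C\bar e(r)+C(r\,\bar e(r))^{N/(N-1)}.
\]
Let $\theta\le\frac16$ and $2\le L\le\theta R$. We use \eqref{master} at radius $\theta R$, and bound its first term by \eqref{poisson1} on $B_{R/2}$, recalling that $|Q_L|\le C/L$. We get
\[
\bar e(\theta R)\le\Big[C_1+C_\theta\Big(\frac1L+\frac{L^2}R+(R\,\bar e(R))^{\frac1{N-1}}\Big)\Big]\bar e(R),
\]
with $C_1$ independent of $\theta$. Choose $\theta$ with $C_1+1\le\theta^{-1/12}$, then $L$, and then $R_0$ and $\ve_0$. We obtain $\bar e(\theta R)\le\theta^{-1/12}\bar e(R)$. The smallness condition passes from $R$ to $\theta R$, so by iteration $\bar e(1)\le CR^{1/12}\bar e(R)$.

Finally, interior estimates for the linearized system give $\|\nabla'u\|_1^2\le C\bar e(1)$ on $B_{1/2}$. This also bounds the oscillation of $\dist_{H^1}(u,\cZ)$ on $B_{1/2}$. By \eqref{coerc} we get $e_1(x')\le C\bar e(1)$, and \eqref{clearing} follows.

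If $B_{2R}(x')$ misses $S_1$, then $\varphi_1-\frac12$ has a constant sign on it, so $\mu(2R)\le C\bar e(2R)\le C/R$. By \eqref{nowall} and \eqref{clearing},
\begin{equation}\label{offwall}
e_1(x')\le C(1+\dist(x',S_1))^{-5/4}.
\end{equation}
In particular, if $S_1=\emptyset$ then $e_1\equiv0$, that is, $u=z(s)$ with $z\in\cZ$.

\step{Step 5: proof of (2).} Suppose that $S_1\neq\emptyset$. We check \textbf{(H1--3)} for $\varphi_1$, $e=e_1/\tau$, $S_1$ and $q=\|U_t\|^2/\tau$. Condition \textbf{(H1)} has been proved. On $S_1$ we have $e_1\ge c$, so \eqref{clearing} forces $R\,\bar e(R)>\ve_0$ for large balls centered on $S_1$. Then \eqref{nowall} gives \textbf{(H3)}.

For \textbf{(H2)}, let $L=R^{1/3}$ and $v(s,x')=U(s-h_L(x'),\rho(x'))$. By \eqref{hamilton} the terms coupling $\nabla h_L$ and $\nabla\rho$ vanish, and
\[
e_1(v)\le\tau q(\rho)+C|\nabla h_L|^2.
\]
Since $U(\pm\infty)=z^\pm$, \eqref{phase1} gives
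\[
\|u-v\|^2\le C\big(e_1+|\varphi_1-\one_{\rho>0}|+e^{-|\rho|/C}+|h-h_L|^2\big).
\]
By (1) and \eqref{hL} with $\gamma=1$, both $\int\zeta|\nabla h_L|^2$ and $R^{-1}\int\zeta|h-h_L|^2$ are at most $CR^{N-4/3}$. So \eqref{sharp} gives \textbf{(H2)}, and (2) follows from Theorem \ref{flatthm}.

\step{Step 6: proof of (3).} Let $\{t=g_0(y)\}$ be the graph given by Theorem \ref{flatthm}. The first bound in \eqref{walldecay} follows from \eqref{graph} and \eqref{offwall}. It implies that $e_2\le C$ and, in view of the sign of $\varphi_1-\frac12$, that the slices are admissible.

For the second bound we may suppose that $R$ is large, that the ball is centered at $0$, and that $g_0(0)=0$. Let $\zeta$ be the weight of $B_R(0)\subset\R^N$. By \textbf{(H2)} with $\rho=t$, \eqref{L1flat} and $\zeta(t,y)\le\zeta(0,y)$,
\[
\int\zeta e_1\le\tau\int\zeta(0,y)\d y+CR^{N-1-\beta}.
\]
On the other hand $\zeta(t,y)\ge\zeta(0,y)(1-C\min\{1,|t|/R\})$, and
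\[
\int\min\{1,|t|/R\}\,e_1(t,y)\d t\le CR^{-1}|g_0(y)|+CR^{-1/4}.
\]
Since $|g_0(y)|\le C(1+|y|)^{1-\beta}$, we conclude that $\int\zeta(0,y)e_2\d y\le CR^{N-1-\beta}$.
\end{proof}

\begin{corollary}\label{planar}
A minimizer on $\R^3$ which is invariant in one direction is, up to an orthogonal change of variables, a well, an element of $\cZ$ or a double layer.
\end{corollary}
\begin{proof}
A constant minimizer is a well, by \eqref{rough} with $v=a^-$. If $u$ is neither constant nor one-dimensional, Theorem \ref{wallthm}(3) applies. Both blow-downs inherit the invariance, so the invariant direction is the $y$-axis. Then $e_2$ is constant, and it vanishes by \eqref{walldecay}.
\end{proof}

\section{One double layer: two-dimensional symmetry}\label{sectionUnique}

In this section we add two assumptions on $U$:
\begin{description}
\item[(Uniq)] every double layer is of the form $U(s-s_0,t-t_0)$;
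\item[(ND)] every solution of $\Delta\phi=\nabla^2W(U)\phi$ of the form $\phi=w-\eta(t)U_s$, with $w\in H^1(\R^2,\R^n)$ and $\eta'\in L^2(\R)$, is a linear combination of $U_s$ and $U_t$.
\end{description}
Solutions of this form are bounded (Remark \ref{bounded}). So \textbf{(ND)} holds under the usual nondegeneracy condition, namely that $U_s$ and $U_t$ span the bounded Jacobi fields. We can now state our main theorem.

\begin{theorem}\label{mainthm}
Assume $\mathbf{(A1\text{--}3)}$, $\mathbf{(Uniq)}$ and $\mathbf{(ND)}$, and let $2\le d\le7$. Then, up to a rigid motion of $\R^d$, the minimizers on $\R^d$ are exactly
\[
a^-,\qquad a^+,\qquad z^-(x_1),\qquad z^+(x_1),\qquad U(x_1,x_2).
\]
The same list contains every asymptotically flat minimizer on $\R^8$. In any dimension, it contains every asymptotically flat minimizer for which a blow-down of $\varphi_1$ is a half-space.
\end{theorem}

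By Theorem \ref{wallthm}, it remains to improve $\fint_{B_R}e_2\le CR^{-\beta}$ to $e_2\equiv0$. There is no spectral gap at $U$, since a slowly varying translation $T_{\eta(t)}U(t)$ costs almost nothing. We therefore expand $\E$ in variables that separate this mode from the others.

\subsection{Stability of the double layer}
For $(w,p)\in H^1(\R^2,\R^n)\times L^2(\R)$, let $\cN(w,p)$ be the norm of the pair, and let
\[
\Q(w,p)=\int_\R\Big(\|w_t-pU_s\|^2+2p\la U_{st},w\ra+\|w_s\|^2+\la\nabla^2W(U)w,w\ra\Big)\d t.
\]
The next lemma does not use \textbf{(Uniq)} or \textbf{(ND)}.

\begin{lemma}\label{secondvar}
Let $\eta'=p$. If $\sup_t\|w\|_1\le1$, then
\begin{multline}\label{taylor}
\big|\E(T_\eta(U+w))-\tau-\tfrac12\Q(w,p)\big|\\
\le C\Big(\sup_t\|w\|_1+\sup_{0\le\lambda\le1}\|\nabla^2W(U+\lambda w)-\nabla^2W(U)\|_{L^\infty}\Big)\cN(w,p)^2,
\end{multline}
where $C$ depends only on $\sup_t\|U_s\|$. The form $\Q$ is nonnegative, and $\Q(w,p)=0$ if and only if $\phi=w-\eta U_s$ solves $\Delta\phi=\nabla^2W(U)\phi$.
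\end{lemma}
\begin{proof}
Let $V=T_\eta(U+w)$. Then $T_{-\eta}V_t=U_t+\xi$, where $\xi=w_t-p(U_s+w_s)$. By \eqref{hamilton}, $\la U_t,\xi\ra=\la U_t,w_t\ra+p\la U_{st},w\ra$. The first-order terms in $w$ cancel because $U$ is a solution. Hence
\begin{multline*}
\E(V)-\tau=\int\Big(\tfrac12\|\xi\|^2+p\la U_{st},w\ra+\tfrac12\|w_s\|^2\Big)\d t\\
+\int_{\R^2}\big(W(U+w)-W(U)-\nabla W(U)\cdot w\big),
\end{multline*}
which gives \eqref{taylor}. By minimality $\Q\ge0$ on smooth compactly supported pairs, and so on all pairs.

Consequently $\Q(w,p)=0$ if and only if both partial differentials of $\Q$ vanish at $(w,p)$. The differential of $\frac12\Q$ in $w$ is
\[
-\Delta w+\nabla^2W(U)w+p'U_s+2pU_{st}=-\Delta\phi+\nabla^2W(U)\phi.
\]
For $\lambda\in H^1(\R)$, the integrand of $\Q(\lambda U_s,\lambda')$ is the derivative of $\lambda^2\la U_{st},U_s\ra$, so this pair is in the kernel of $\Q$. Thus, if the differential in $w$ vanishes, the differential in $p$ vanishes on all the functions $\lambda'$, which are dense in $L^2(\R)$.
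\end{proof}

\begin{remark}\label{bounded}
The vanishing of the differential in $p$ reads $p\|U_s\|^2=\frac{\d}{\d t}\la w,U_s\ra-2\la w,U_{st}\ra$. By \eqref{hamilton}, $p-\frac{\d}{\d t}(\la w,U_s\ra/\|U_s\|^2)$ is then integrable. So $\eta$ is bounded, and by elliptic estimates so is $\phi$.
\end{remark}

Let $\mathcal L_A$ be the set of admissible curves $V\in C^1(\R,z^++H^1)$ with values in $\cP_A$ such that
\[
\|V_t\|^2+\W(V)\le A(1+|t|)^{-5/4}.
\]
By \eqref{omega} and continuity, such curves satisfy
\begin{equation}\label{tails}
\|V(t)-T_{m(V(t))}z^\pm\|_1^2\le C(1+|t|)^{-5/4}\qquad\text{for }\pm t\ge0.
\end{equation}
Ascoli's theorem, Fatou's lemma and \eqref{tails} give the following compactness property.

\begin{lemma}\label{compact}
If $V_i\in\mathcal L_A$, $m(V_i(0))$ is bounded and $\E(V_i)\to\tau$, then a subsequence converges in $z^++H^1$, locally uniformly in $t$, to a double layer.
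\end{lemma}

We locate the transition of an admissible curve by $G(V)=\int(\one_{t>0}-\kappa(V(t)))\d t$. Note that $G(V(\cdot-c))=G(V)+c$. We translate $U$ in $t$ so that $G(U)=0$.

\begin{prop}\label{stability}
Let $V\in\mathcal L_A$ with $G(V)=0$. Put $\eta(t)=m(V(t))-m(U(t))$ and $w=T_{-\eta}V-U$. Then
\[
\cN(w,\eta')^2\le C\,(\E(V)-\tau),
\]
where $C$ depends on $V$ only through $A$.
\end{prop}
\begin{proof}
Let $p=\eta'$ and $\xi=T_{-\eta}V_t-U_t=w_t-p(U_s+w_s)$. We have
\[
p=\la\nabla m(U+w),U_t+\xi\ra-\la\nabla m(U),U_t\ra,
\]
and therefore
\begin{equation}\label{pxi}
|p|+\|w_t\|\le C(\|\xi\|+\|w\|).
\end{equation}
By \eqref{tails}, $\|w\|_1^2+\|\xi\|^2\le C(1+|t|)^{-5/4}$. In particular $\cN(w,p)\le C$. The identities $m(U+w)=m(U)$ and $G(U+w)=G(U)$ give
\begin{equation}\label{constraints}
|\la\nabla m(U),w\ra|\le C\|w\|^2\ \text{ for all }t,\qquad\Big|\int\la\nabla\kappa(U),w\ra\d t\Big|\le C\int\|w\|^2\d t.
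\end{equation}

Suppose that $\E(V_i)-\tau=o(\cN_i^2)$ along a sequence, where $\cN_i=\cN(w_i,p_i)>0$. After a translation in $s$ we have $\eta_i(0)=0$. By Lemma \ref{compact} and \textbf{(Uniq)}, $V_i\to U$. With the uniform bound on the tails, this gives $\sup_t\|w_i\|_1\to0$ and $w_i\to0$ in $L^2(\R^2)$. Set $(\bar w_i,\bar p_i,\bar\xi_i)=(w_i,p_i,\xi_i)/\cN_i$. By \eqref{taylor}, $\Q(\bar w_i,\bar p_i)\to0$.

Pass to a subsequence with a weak limit $(\bar w,\bar p)$. Since $\Q$ is nonnegative, it is weakly lower semicontinuous, and $\Q(\bar w,\bar p)=0$. By Lemma \ref{secondvar} and \textbf{(ND)}, $\bar w=\lambda(t)U_s+cU_t$ for a function $\lambda$ and a constant $c$. By \eqref{constraints}, $\la\nabla m(U),\bar w\ra=0$ and $\int\la\nabla\kappa(U),\bar w\ra\d t=0$. But
\[
\la\nabla\kappa(U),U_s\ra=0,\qquad\int\la\nabla\kappa(U),U_t\ra\d t=1,\qquad\la\nabla m(U),U_s\ra=-1.
\]
So $c=0$ and $\lambda=0$. Hence $\bar w_i\to0$ in $L^2_{loc}(\R^2)$. By the decay of $U_{st}$, also $\la U_{st},\bar w_i\ra\to0$ in $L^2(\R)$.

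For $|t|$ and $i$ large, $U(t)$ is close to $z^\pm$, and $\bar w_i(t)$ is almost orthogonal to $\dot z^\pm$ by \eqref{constraints}. Thus \textbf{(A1)} and \textbf{(A3)} give
\[
\|\partial_s\bar w_i\|^2+\la\nabla^2W(U)\bar w_i,\bar w_i\ra\ge c\|\bar w_i\|_1^2.
\]
For bounded $t$ the same holds by \textbf{(A1)}, up to a multiple of the integral of $|\bar w_i|^2$ over a bounded interval. Since $\bar p_i\partial_sw_i\to0$ in $L^2(\R^2)$, we deduce from $\Q(\bar w_i,\bar p_i)\to0$ that $\int(\|\bar\xi_i\|^2+\|\bar w_i\|_1^2)\d t\to0$. By \eqref{pxi}, this contradicts $\cN(\bar w_i,\bar p_i)=1$.
\end{proof}

\subsection{Vanishing of the excess}

\begin{proof}[Proof of Theorem \ref{mainthm}]
We know that the five maps are minimizers. For the converse, we may assume that $u$ is as in Theorem \ref{wallthm}(3). It suffices to prove that $e_2\equiv0$, for then $u$ is independent of $y$ and is a double layer.

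\step{Step 1: decomposition of $u$.} Let $g(y)=G(u(\cdot,\cdot,y))$. By \eqref{walldecay}, $\nabla\kappa(u)$ vanishes for $|t-g_0(y)|\ge C$. Hence $g$ is $C^1$, with $|g-g_0|\le C$ and $|\nabla g|^2\le Ce_2\le C$. Put $\bar t=t-g(y)$, and define the following functions of $(t,y)$:
\[
\eta=h-m(U(\bar t)),\qquad w=T_{-\eta}u-U(\bar t),\qquad Y=T_\eta U(\bar t),\qquad Y'=T_\eta U_t(\bar t),
\]
\[
D=\|w\|_1^2+\|u_t-Y'\|^2+\|\nabla_yu\|^2+\|Y'\|^2|\nabla g|^2+|\nabla'\eta|^2.
\]
Proposition \ref{stability} applies to each slice of $u$, translated by $g(y)$, with a uniform $A$. Moreover $|\nabla_y\eta|\le C(\|\nabla_yu\|+\|Y'\||\nabla g|)$. Therefore
\begin{equation}\label{Dbound}
\int D(t,y)\d t\le Ce_2(y).
\end{equation}
In the rest of the proof, $B_r$ is the ball of $\R^{d-2}$ centered at the origin. For $R\ge L\ge2$, to be chosen, we set
\[
\Theta=\sup_{r\ge R}\ r^\beta\fint_{B_r}e_2,
\]
which is finite by \eqref{walldecay}. The constants below do not depend on $R$ or $L$.

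\step{Step 2: the displacement of the interface.} Since $\la U_s,U_t\ra=0$, we have $\sigma\nabla'[m(U(\bar t))]=\la\omega(Y),Y'\ra\nabla'\bar t$. Subtracting this from \eqref{heighteq}, we get $\sigma\Delta\eta=\dv\tilde Q$ in $\R^{d-1}$, where
\[
\tilde Q=\la\omega(u),\nabla'u-Y'\nabla'\bar t\ra+\la\omega(u)-\omega(Y),Y'\ra\nabla'\bar t.
\]
By \eqref{omega} and \eqref{walldecay}, $|\tilde Q|\le C(1+|\bar t|)^{-5/8}\sqrt D$. This source is not quadratic, but it is concentrated near the wall. Indeed the mollification of $(1+|\bar t|)^{-5/4}$ at scale $L$ is at most $C/L$, and the Cauchy--Schwarz inequality gives
\[
|\tilde Q_L|^2\le CL^{-1}D_L.
\]
By \eqref{Dbound}, the means of $|\nabla'\eta_L|^2$ over large balls of $\R^{d-1}$ tend to $0$. We apply \eqref{poisson2} to $\eta_L$ on the ball of radius $2r$ centered at $(t,0)$, and take the $L^2$ norm with respect to $t$. For $r\ge R$ we obtain
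\begin{equation}\label{etaL}
\Big(\fint_{B_r}\int|\nabla'\eta_L|^2\d t\Big)^{1/2}\le C\sum_{i\ge1}\Big(\fint_{B_{2^ir}}\int|\tilde Q_L|^2\d t\Big)^{1/2}\le C\big(L^{-1}\Theta r^{-\beta}\big)^{1/2}.
\end{equation}

\step{Step 3: the displacement of the wall.} The equation for $u$ gives $\dv_y\la u_t,\nabla_yu\ra=\partial_t(e_1-\|u_t\|^2)$. By \eqref{walldecay}, the field $\tilde\Pi(y)=\int\la u_t,\nabla_yu\ra\d t$ is therefore divergence free. Now
\[
T_{-\eta}\nabla_yu=-U_t(\bar t)\nabla g+\nabla_yw-(U_s(\bar t)+w_s)\nabla_y\eta.
\]
Replacing $u_t$ by $Y'$, and using \eqref{hamilton} and \eqref{Dbound}, we find
\[
\tilde\Pi=-\tau\nabla g+\int\la U_t(\bar t),\nabla_yw\ra\d t+O(e_2).
\]
Let $b(y)=\int\la U_t(\bar t),w\ra\d t$, so that $b^2\le Ce_2$. The last integral equals $\nabla b+\nabla g\int\la U_{tt}(\bar t),w\ra\d t=\nabla b+O(e_2)$. Hence
\[
\tau\Delta g=\dv\hat Q,\qquad\hat Q=\nabla b+O(e_2).
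\]
We mollify, put the derivative of $b$ on the mollifier, and use \eqref{walldecay}:
\[
|\hat Q_L(y)|^2\le\frac C{L^2}\fint_{B_L(y)}e_2+C\Big(\fint_{B_L(y)}e_2\Big)^2\le CL^{-\beta}\fint_{B_L(y)}e_2.
\]
The means of $|\nabla g_L|^2$ over large balls tend to $0$. So \eqref{poisson2} gives
\begin{equation}\label{gL}
\fint_{B_r}|\nabla g_L|^2\le CL^{-\beta}\Theta r^{-\beta}\qquad\text{for }r\ge R.
\end{equation}

\step{Step 4: conclusion.} Let $v(s,t,y)=U(s-\eta_L(t,y),t-g_L(y))$. Its slices are admissible. By \eqref{hamilton} and \eqref{Dbound},
\begin{align*}
e_2(v)&=\frac\tau2|\nabla g_L|^2+\frac12\int\|U_s(t-g_L)\|^2\,|\nabla'\eta_L|^2\d t,\\
\int_{\R^2}|u-v|^2&\le C\Big(e_2+|g-g_L|^2+\int|\eta-\eta_L|^2\d t\Big).
\end{align*}
The mean of the last expression over $B_{2r}$ is at most $CL^2\fint_{B_{3r}}e_2$. Thus \eqref{rough} with $j=2$, \eqref{etaL} and \eqref{gL} give
\[
\Theta\le C\big(L^{-\beta}+L^2/R\big)\Theta.
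\]
We choose $L$ and then $R$ so that the coefficient is less than $1$. Then $\Theta=0$, and $e_2\equiv0$.
\end{proof}

\section{Several double layers: three-dimensional minimizers}\label{sectionThree}

We now drop \textbf{(Uniq)} and \textbf{(ND)}. Let $\mathcal D$ be the set of all double layers, with the topology of locally uniform convergence on $\R^2$. The translates of one double layer form a connected and closed subset of $\mathcal D$, since a limit of diverging translates is a well or a connection. So $\mathcal D$ is disconnected if the number of double layers modulo translations is finite and at least two.

\begin{theorem}\label{threethm}
Assume $\mathbf{(A1\text{--}3)}$ and that $\mathcal D$ is disconnected. Then there is a minimizer $u:\R^3\to\R^n$ which is invariant in no direction.
\end{theorem}

It would be natural to look for a geodesic between two double layers. However, their shifts $c^+-c^-$ in \eqref{double} may differ, in which case they are at infinite $L^2$ distance however they are translated. We use a topological argument instead.

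\begin{proof}
Write $\mathcal D=\mathcal D_1\cup\mathcal D_2$, with $\mathcal D_i$ disjoint, closed and non-empty. Each $\mathcal D_i$ is invariant under translations. Pick $U^i\in\mathcal D_i$, and $M\ge M_0$ with $|U^i|\le M$. Let $\pi:\R^n\to\R^2$ be a continuous extension of a homeomorphism from $\Gamma$ onto the unit circle. The set
\[
\mathcal M=\{u\text{ minimizer on }\R^3:\ |u|\le M,\ \pi(u(0))=0\}
\]
is compact for locally uniform convergence. We assume that each of its elements is invariant in some direction, and look for a contradiction.

\step{Step 1: splitting of $\mathcal M$.} Wells and connections take their values in $\Gamma$. By Corollary \ref{planar}, we have $\mathcal M=\mathcal M_1\cup\mathcal M_2$, where $\mathcal M_i$ consists of the elements of the form $V\circ O$ with $V\in\mathcal D_i$ and $O\in O(3)$. The oriented axes $s$ and $t$ of such a map are determined by the blow-downs of $\varphi_0$ and $\varphi_1$. Hence $V$ is determined by $V\circ O$, and $\mathcal M_1\cap\mathcal M_2=\emptyset$.

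The double layers $V$ which occur satisfy the conclusions of Theorem \ref{wallthm} with uniform constants, and $V(0,0)$ stays away from $\Gamma$. The latter fact bounds $|m(V(\cdot,0))|$ from above and $\W(V(\cdot,0))$ from below, and so bounds $|g_0|$. Thus these $V$ lie in a fixed $\mathcal L_A$. By Lemma \ref{compact}, $\mathcal M_1$ and $\mathcal M_2$ are compact.

\step{Step 2: a penalized problem.} Let $\ve>0$ be small. Choose smooth functions $\eta_i$, vanishing on $[-1/\ve,1/\ve]$ and constant near $\pm\infty$, such that $V^i=T_{\eta_i}U^i$ satisfies $V^i(\pm\infty)=z^\pm$. If they vary slowly enough, then $|\eta_i'|\le1$ and, by \eqref{hamilton}, $\E(V^i)\le\tau+\ve^3$. Now $V^1-V^2\in L^2(\R^2)$.

Let $u^0=(1-\theta(y))V^1+\theta(y)V^2$, where $\theta$ is $2\ell$-periodic and $1$-Lipschitz, equal to $0$ on $[1,\ell]$ and to $1$ on $[\ell+1,2\ell]$. By \eqref{semiconvex}, we can take $\ell\ge\ve^{-2}$ so large that $\int_0^{2\ell}e_2(u^0)\le3\ell\ve^3$. We minimize
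\[
\int_0^{2\ell}\Big(e_2(u)+\ve\int_{\R^2}|u-u^0|^2\Big)\d y
\]
among maps $u\in H^1_{loc}$ which are $2\ell$-periodic in $y$ and satisfy $|u|\le M$. If this quantity is finite, then $u-u^0\in H^1(\R,L^2)$ for a.e.\ $y$, so the slices are admissible and $e_2(u)\ge0$. A solution $u^\ve$ exists, by local compactness and Fatou's lemma applied to $e_1\ge0$.

By \textbf{(A2)}, projecting the values onto $\overline B_M$ does not increase the functional. So $u^\ve$ also minimizes without the constraint $|u|\le M$, and it solves $\Delta u=\nabla W(u)+2\ve(u-u^0)$. The maps $u^\ve$ are thus bounded in $C^{1,1/2}$, and every limit of translates of $u^\ve$ as $\ve\to0$ is a minimizer. Since $u^\ve-u^0$ is Lipschitz and square integrable over a period, it tends to $0$ as $|(s,t)|\to\infty$, uniformly in $y$.

The integral of $|u^\ve-u^0|^2$ over a period is at most $3\ell\ve^2$. Hence $[1,\ell]$ and $[\ell+1,2\ell]$ contain intervals of length $2/\ve$, with centers $y_1$ and $y_2$, over which it is at most $C\ve$. By the Lipschitz bound,
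\begin{equation}\label{slabs}
\sup_{|y-y_i|\le1/\ve}|u^\ve-V^i|\to0\qquad\text{as }\ve\to0.
\end{equation}

\step{Step 3: following the wall.} On the boundary of a large square of the $(s,t)$-plane, $u^\ve(\cdot,\cdot,y)$ runs once along $\Gamma$, up to an error which is small uniformly in $y$. So $\pi\circ u^\ve(\cdot,\cdot,y)$ has no zero there and has degree $\pm1$. By the continuation principle of Leray and Schauder \cite{LS}, the set $\{\pi\circ u^\ve=0\}$ contains a compact connected set $\Sigma_\ve$ which meets both planes $\{y=y_1\}$ and $\{y=y_2\}$.

The set $\{u^\ve(x+\cdot):x\in\Sigma_\ve\}$ is connected. By Step 2, for small $\ve$ it lies in any given neighbourhood of $\mathcal M_1\cup\mathcal M_2$. Let $x=(s,t,y_i)\in\Sigma_\ve$. By \eqref{slabs}, $V^i(s,t)$ stays away from $\Gamma$ as $\ve\to0$. This bounds first $t$ and then $s$. So $u^\ve(x+\cdot)$ subconverges to a translate of $U^i$, which lies in $\mathcal M_i$. Our connected set therefore meets each of two disjoint neighbourhoods of $\mathcal M_1$ and $\mathcal M_2$, and is contained in their union. This is a contradiction.
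\end{proof}

\appendix

\section{About the conditions \textbf{(Uniq)} and \textbf{(ND)}}\label{AppA}

We show that both Theorem \ref{mainthm} and Theorem \ref{threethm} apply to explicit potentials. In the first example the second component condenses, with either sign, in the core of the transition of the first one. This mechanism is familiar in field theory \cite{Witten}.

\begin{theorem}\label{examplethm}
For small $\ve>0$, the potential
\[
W_\ve(u_1,u_2)=\frac12(1-u_1^2)^2+\Big(u_1^2-\frac34\Big)u_2^2+\frac{u_2^4}{4\ve^2}
\]
satisfies $\mathbf{(A1\text{--}3)}$, $\mathbf{(Uniq)}$ and $\mathbf{(ND)}$.
\end{theorem}
\begin{proof}
Write $u=(f,\ve v)$. Then $W_\ve=W_0(f)+\ve^2W_1(f,v)$, where
\[
W_0=\tfrac12(1-f^2)^2,\qquad W_1=(f^2-\tfrac34)v^2+\tfrac14v^4\ge\tfrac14v^2-2W_0.
\]
Conditions \textbf{(A1--2)} are now clear, with $a^\pm=(\pm1,0)$. By the maximum principle, bounded solutions satisfy $|f|\le1$ and $v^2\le\frac32$. For bounded $(f,v)$,
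\begin{equation}\label{hessian}
\nabla^2W_\ve(f,\ve v)=\mathrm{diag}\big(6f^2-2,\ 2f^2-\tfrac32+3v^2\big)+O(\ve).
\end{equation}
The constants below are independent of $\ve$.

\step{Step 1: the connections.} Let $f_0=\tanh$, and consider on $H^1(\R)$
\[
I(v)=\int\tfrac12\dot v^2+W_1(f_0,v)=\int\tfrac12\dot v^2+\tfrac14v^2+\tfrac14v^4-\frac{v^2}{\cosh^2s}.
\]
The last term is weakly continuous, so minimizing sequences subconverge strongly. The operator $-\partial_s^2+2f_0^2-\frac32$ has the eigenfunction $1/\cosh$ with eigenvalue $-\frac12$, so $\min I<0$. Minimizers have a sign, and $I$ is strictly convex in $v^2$. Hence they are $\pm\psi$ for a single $\psi>0$. The operator $-\partial_s^2+2f_0^2-\frac32+\psi^2$ annihilates $\psi$, so it is nonnegative, and it becomes coercive when $2\psi^2$ is added. Also, $-\partial_s^2+6f_0^2-2$ is nonnegative with kernel $\R\dot f_0$, and is thus coercive on functions vanishing at $0$.

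Suppose that $\ve\to0$, $f(0)=0$ and $\W(f,\ve v)=o(\ve^2)$. Comparison with $(f_0,\ve\psi)$ and the lower bound on $W_1$ show that $f$ is a minimizing sequence for $\mathfrak E_{W_0}$ and that $v$ is bounded in $H^1$. Then $f-f_0\to0$ in $H^1$, and $v$ is a minimizing sequence for $I$. So, given $r>0$, there is $\delta>0$ such that for small $\ve$ every profile with $\W\le\delta\ve^2$ has a translate in one of the convex sets
\[
\mathcal O^\pm=\{(f,\ve v):\ f(0)=0,\ \|f-f_0\|_1+\|v\mp\psi\|_1\le r\}.
\]
For small $r$, \eqref{hessian} shows that on $\mathcal O^\pm$ the second variation of $\mathfrak E_{W_\ve}$ is comparable to $\|w\|_1^2$ in all directions $w$ with $w_1(0)=0$. Hence each $\mathcal O^\pm$ contains at most one minimizing connection, and the corresponding kernel is one-dimensional. Minimizing connections exist \cite{MS} and $W_\ve$ is even in $u_2$, so there are exactly two, $z_\ve^\pm\in\mathcal O^\pm$. This is \textbf{(A3)}.

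\step{Step 2: the limit of the double layers.} The segment from $z_\ve^-$ to $z^+_\ve$ shows that $\tau\le C\ve^2$. So \eqref{tail} holds with a uniform constant: it is trivial where $\W\ge\delta\ve^2$, and follows from the convexity in Step 1 elsewhere. After translations, any double layer $U=(f,\ve v)$ therefore satisfies
\[
U(-\infty)=z_\ve^-,\qquad\|U_t\|_1\le C\ve e^{-|t|/C}.
\]
Thus $\sup_t\|f-f_0\|_1\to0$, and the maximum principle gives $|v|\le Ce^{-|s|/C}$. Along a subsequence, $v$ converges in $C^1_{loc}$ and for the norm $\sup_t\|\cdot\|_1$ to a function $\Psi$. It tends to $\pm\psi$ exponentially as $t\to\pm\infty$, and it minimizes $\int\frac12|\nabla\Psi|^2+W_1(f_0,\Psi)$ under compactly supported perturbations.

This is a scalar problem. Two such limits, or their translates in $t$, differ by a function in $H^1(\R^2)$. Their maximum and minimum are therefore competitors, with the same total energy, and so are minimizers too. By the strong maximum principle, the two functions are equal or strictly ordered. It follows that $\Psi$ is unique up to translation in $t$, and that $\Psi_t>0$.

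The operator $-\Delta+2f_0^2-\frac32+3\Psi^2$ has positive essential spectrum by Step 1, and it annihilates $\Psi_t\in H^1(\R^2)$. So $\Psi_t$ is its ground state. Its quadratic form is thus coercive on the hyperplane $\{\la w_2(\cdot,0),\psi\ra=0\}$ of $H^1(\R^2)$, which does not contain $\Psi_t$.

\step{Step 3: coercivity.} By the implicit function theorem we can write $U(t)=T_{\alpha(t)}\hat U(t)$, where $\hat U=(\hat f,\ve\hat v)$ satisfies $\la\hat f(t),\dot f_0\ra=0$. Here $\sup|\alpha|\to0$ and $|\alpha'|\le C\ve e^{-|t|/C}$. After a bounded translation in $t$ we also have $\la\hat v(0),\psi\ra=0$, and this determines the limit $\Psi$. By \eqref{hessian}, the form $\Q$ of $U$ converges in norm to
\[
\int_{\R^2}|\partial_tw_1-p\dot f_0|^2+|\partial_sw_1|^2+(6f_0^2-2)w_1^2+|\nabla w_2|^2+(2f_0^2-\tfrac32+3\Psi^2)w_2^2.
\]
Consider the constraints
\begin{equation}\label{gauge}
\la w_1(\cdot,t),T_{\alpha(t)}\dot f_0\ra=0\ \text{ for all }t,\qquad\la w_2(\cdot,0),T_{\alpha(0)}\psi\ra=0.
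\end{equation}
For $\alpha=0$ they make $\partial_tw_1$ orthogonal to $p\dot f_0$, and the limit form is then coercive by Steps 1 and 2. The constraints are given by operators $H^1(\R^2)\to H^1(\R)\times\R$ which converge in norm to a surjective one. Hence $\Q\ge c\,\cN^2$ under \eqref{gauge}, for small $\ve$.

\step{Step 4: conclusion.} Let $U^*=T_{\alpha^*}\hat U^*$ be another double layer, normalized in the same way. Then $U^*=T_\eta(U+w)$, with $\eta=\alpha^*-\alpha$ and $w=T_\alpha(\hat U^*-\hat U)$. The curves $\hat U$ and $\hat U^*$ have the same limits, so $w\in H^1(\R^2)$. Moreover $w$ satisfies \eqref{gauge}, and $\sup_t(\|w_1\|_1+\ve^{-1}\|w_2\|_1)\to0$ as $\ve\to0$. By \eqref{taylor} and \eqref{hessian},
\[
0=\E(U^*)-\tau\ge(c/2-o(1))\,\cN(w,\eta')^2.
\]
So $w=0$ and $\eta$ is constant, which is \textbf{(Uniq)}.

The kernel of $\Q$ contains $(U_t,0)$ and the pairs $(\lambda U_s,\lambda')$ with $\lambda\in H^1(\R)$. By adding a pair of the second kind, any pair can be made to satisfy the first constraint in \eqref{gauge}. Applied to $(U_t,0)$, this produces $w=U_t+\alpha'U_s$, for which
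\[
\la w_2(\cdot,0),T_{\alpha(0)}\psi\ra=\ve\big(\la\Psi_t(\cdot,0),\psi\ra+o(1)\big)\ne0.
\]
Hence every element of the kernel satisfies both constraints after adding a combination of these pairs, and it then vanishes by Step 3. In view of Lemma \ref{secondvar}, this is \textbf{(ND)}.
\end{proof}

\begin{corollary}
There is a potential on $\R^3$ which satisfies $\mathbf{(A1\text{--}3)}$ and whose set of double layers is disconnected.
\end{corollary}
\begin{proof}
Fix $W_\ve$ as above, with its double layer $U$. By the degree argument of Section \ref{sectionThree}, $U$ takes values outside $\Gamma$. So we can choose $0\le b\in C_c^\infty(\R^2\setminus\Gamma)$ such that $-\Delta+1-2b(U)$ is not a nonnegative operator. Let
\[
\tilde W(u)=W_\ve(u_1,u_2)+\frac12u_3^2-b(u_1,u_2)\,\frac{\delta^2u_3^2}{\delta^2+u_3^2}.
\]
Then $\tilde W\ge(1-C\delta^2)W_\ve+\frac12u_3^2$. Planar paths between the wells which meet the support of $b$ have $\mathfrak E_{W_\ve}\ge\sigma+c$, because $d_K(a^-,\cdot)+d_K(\cdot,a^+)>\sigma$ outside $\Gamma$. So for small $\delta$ the minimizing connections of $\tilde W$ are the translates of $(z^\pm_\ve,0)$, and \textbf{(A1--3)} hold.

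If $V$ is a double layer for $\tilde W$, then $(V_1,V_2,|V_3|)$ has the same action and hence solves the system. By the strong maximum principle, $V_3$ is positive, negative or identically zero. In the last case $V$ would be a translate of $(U,0)$, which is unstable by the choice of $b$. Both signs occur, by symmetry, and the sign of $V_3(0,0)$ disconnects the set of double layers.
\end{proof}

\end{document}
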